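\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bg}{\mathbf{g}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{outline}{Outline}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\def\madm{m_{\mathrm{ADM}}}
\def\mb{m_{\mathrm{B}}}

\begin{document}

\title[$C^0$ gluing and Bartnik mass minimizers]{Gluing scalar curvature bounds under $C^0$ convergence and regularity of Bartnik mass minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

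\begin{abstract}
We show that two metrics with a common lower bound on scalar curvature can be glued, with arbitrarily small loss in the bound, as soon as both are uniformly close to one continuous metric on the gluing region. No derivative is controlled, and the dimension is arbitrary. For nonnegative scalar curvature there is no loss near a smooth metric that is not static vacuum. The proof turns the Ricci flow into a Lorentzian spacetime and takes an almost maximal slice. We deduce a $C^0$ semicontinuity theorem for the Bartnik mass. In dimension three, for a region whose Bartnik mass lies strictly between zero and the Schwarzschild value, we show that every asymptotically flat $C^0$ limit of a mass-minimizing sequence is smooth and static vacuum outside the minimizing hull of its boundary, and that its mass is exactly the Bartnik mass.
\end{abstract}

\maketitle

\section{Introduction}

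In \cite{JL}, J. Jauregui and D. Lee extended the semicontinuity theorem of \cite{J1} to uniform convergence of metrics.

\begin{thm}[Jauregui--Lee]\label{thm:JL}
Consider smooth asymptotically flat 3-manifolds $(M_i,g_i)$ with nonnegative scalar curvature, empty or minimal boundary, and no other compact minimal surfaces. If they have a $C^0$ asymptotically flat limit in the pointed $C^0$ Cheeger--Gromov sense, then Huisken's isoperimetric mass of the limit is at most $\liminf \madm(M_i,g_i)$.
\end{thm}

Their motivation was Bartnik's conjecture \cite{Bar} that among the asymptotically flat extensions of a given region there is one of least mass, and that it is static vacuum. The direct method for this problem needs compactness, semicontinuity, and regularity. Theorem \ref{thm:JL} addresses the second step. It was later extended to intrinsic flat convergence \cite{JL2}, and there are now several positive mass theorems for continuous metrics \cite{AFNP,MY2,BG2,FGP}.

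The regularity step needs a different kind of tool. To learn anything about the limit of a minimizing sequence, one has to cut out a piece of each term and paste in a competitor, while keeping $R\ge0$. Our main result is that uniform closeness is enough for this.

\begin{thm}[$C^0$ gluing]\label{thm:glue}
Let $M$ be a smooth manifold of dimension $n\ge3$, let $\zeta:M\to[0,1]$ be smooth, and suppose that the closure of $\{0<\zeta<1\}$ is a compact subset of an open set $U\subset\interior M$. Let $h$ be a continuous metric on $U$, and let $\kappa\in C^\infty(U)$, $\epsilon>0$, and $0<\theta<\frac12$. Then there are $\delta,C>0$ with the following property. If $g_1,g_2$ are smooth metrics on $M$ with
\[
|g_j-h|<\delta\quad\text{and}\quad R(g_j)\ge\kappa\quad\text{on }U\qquad(j=1,2),
\]
then there is a smooth metric $g$, equal to $\zeta g_1+(1-\zeta)g_2$ outside a compact subset of $U$, such that
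\[
|g-h|<\epsilon\quad\text{and}\quad R(g)\ge\kappa-C\sup_U|g_1-g_2|^\theta\quad\text{on }U.
\]
\end{thm}

Thus, away from $U$, the metric $g$ is exactly $g_1$ on one side and exactly $g_2$ on the other. The constants do not depend on any derivative of $g_1$ or $g_2$.

Call a connected smooth Riemannian manifold \emph{static vacuum} if it carries a function $V>0$ with $\Delta V=0$ and $\nabla^2V=V\Ric$.

\begin{thm}[Gluing without loss]\label{thm:exact}
In Theorem \ref{thm:glue}, suppose that $\kappa=0$, that $U$ is connected, and that $h$ is smooth with $R(h)\ge0$. If $(U,h)$ is not static vacuum, then $g$ can be chosen with $R(g)\ge0$ on $U$.
\end{thm}

The exception is necessary. By the positive mass theorem, a nonflat ball with $R\ge 0$ cannot be glued to a Euclidean exterior without loss.

M. Gromov \cite{Gro} and R. Bamler \cite{Bam} proved that lower scalar curvature bounds pass to $C^0$ limits. P. Burkhardt-Guim \cite{BG} developed the Ricci flow theory of such limits, and quantitative versions appear in \cite{MY1,Lee}. Those arguments change the metric everywhere. The gluing theorems we know of, which do leave it unchanged outside a given region, all require control of derivatives. Corvino's method \cite{Cor,Del} uses closeness of at least two derivatives. Y. Mao, S.-J. Oh, and Z. Tao \cite{MOT} work near the Euclidean metric on $\R^3$ in $H^s$, $s>\frac32$. The constructions of \cite{BMN,BH} assume agreement along a submanifold and a condition on first derivatives. The localized $C^0$-small deformations of \cite{Loh,TW} go in the opposite direction, since they decrease scalar curvature.

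Our first application concerns the outward-minimizing version $\mb$ of the Bartnik mass, which is recalled in Section \ref{sec:def}. It is monotone under inclusion of outward-minimizing regions. We show that monotonicity persists when the two regions carry different metrics that are uniformly close.

\begin{thm}[$C^0$ semicontinuity of the Bartnik mass]\label{thm:semi}
Let $(X,h)$ be a smooth compact manifold with boundary, of dimension $n\ge3$, with $R(h)\ge0$. Let $\Omega_0,\Omega_1\subset X$ be smooth domains with $\Omega_0\subset\interior\Omega_1$. Assume that $\Omega_0$ is strictly outward-minimizing in $X$, and that $\interior\Omega_1\smallsetminus\Omega_0$ is connected and not static vacuum. Then there is $\delta>0$ such that
\[
\mb(\Omega,g)\le\mb(\Omega',g')
\]
whenever $g,g'$ are smooth metrics on $X$ within $\delta$ of $h$ with nonnegative scalar curvature, $\Omega\subset\Omega_0$ is a smooth domain that is outward-minimizing in $(X,g)$, and $\Omega'$ is a smooth domain with $\Omega_1\subset\Omega'\subset X$.
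\end{thm}

Taking $g=h$ gives a lower semicontinuity statement, and taking $g'=h$ gives an upper one. The closest earlier result is S. McCormick's continuity theorem \cite{McC}, which controls derivatives of the boundary data and assumes a convexity condition. The difficulty of proving lower semicontinuity, even for smooth convergence, is pointed out in \cite{AJ}.

Our second application carries out the interior regularity step of the direct method and identifies the mass of the limit.

\begin{thm}[Limits of minimizing sequences]\label{thm:min}
Let $\Omega$ be a compact 3-manifold with nonnegative scalar curvature and boundary $\Sigma$, and suppose that
\begin{equation}\label{eq:threshold}
0<\mb(\Omega)<\sqrt{|\Sigma|/16\pi}.
\end{equation}
Let $(M_i,g_i)$ be admissible extensions, with base points on $\Sigma$, whose masses tend to $\mb(\Omega)$. Suppose that they converge in the pointed $C^0$ Cheeger--Gromov sense to a $C^0$ asymptotically flat manifold $(N,h)$. Let $E\subset N$ be the exterior of the minimizing hull of $\partial N$. Then $(E,h)$ is isometric to a smooth, asymptotically flat, static vacuum manifold whose potential tends to $1$ at infinity and whose ADM mass equals $\mb(\Omega)$.

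If $\partial N$ is strictly outward-minimizing, then $E=\interior N$.
\end{thm}

Here an isometry is a homeomorphism that preserves lengths. It need not be differentiable in the given coordinates. Minimizers that are \emph{assumed} to be smooth are known to be static under standard hypotheses \cite{Cor,AJ}, and Z. An and L.-H. Huang \cite{AH} recently constructed local minimizers near Euclidean data. Theorem \ref{thm:min} requires neither differentiability of the limit nor smallness of the data. Its conclusions are those asked of the limit in \cite[Conjecture 7.6]{Sor}.

Theorem \ref{thm:min} does not settle Bartnik's conjecture. We do not prove that a convergent minimizing sequence exists, and we do not prove regularity at $\partial N$. Minimizers can fail to exist \cite{MS,AJ}, so compactness must use some further hypothesis.

\begin{outline}
Section \ref{sec:def} fixes notation, and Section \ref{sec:outline} describes the strategy. Section \ref{sec:flow} contains the Ricci flow estimates, which are used in Section \ref{sec:local} to localize the flow and prove Theorem \ref{thm:glue}. Section \ref{sec:conf} treats conformal deformations and proves Theorem \ref{thm:exact}. The last two sections prove Theorems \ref{thm:semi} and \ref{thm:min}.
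\end{outline}

\section{Some definitions and notation}\label{sec:def}

A \emph{smooth domain} is a compact submanifold of codimension zero with smooth boundary. We write $D\Subset D'$ if the closure of $D$ is a compact subset of $\interior D'$. Differences of metrics are measured with $h$, or with a uniformly equivalent metric.

Asymptotically flat manifolds are connected and have one end. In the smooth case we require $g-\delta=O_2(|x|^{-p})$ with $p>\frac{n-2}2$, and integrable scalar curvature. In the $C^0$ case we require only that $g$ is continuous and $g-\delta=O(|x|^{-p})$ with $p>0$. The coordinate sphere $S_\rho$ bounds a compact region $B_\rho$. Pointed $C^0$ Cheeger--Gromov convergence $(M_i,g_i)\to(N,h)$ means that there are smooth embeddings of an exhaustion of $N$ into the $M_i$, whose images eventually contain the ball of any given radius about the base point, and which pull $g_i$ back to metrics converging locally uniformly to $h$. We use the embeddings to regard compact subsets of $N$ as subsets of $M_i$.

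A domain $\Omega\subset X$ is \emph{outward-minimizing in $X$} if it has least perimeter among the bounded sets $F$ with $\Omega\subset F\subset X$. Any part of the boundary of $F$ that lies in $\partial X$ is counted. It is \emph{strictly} outward-minimizing if it is the only minimizer, up to null sets. We will use the standard inequality
\begin{equation}\label{eq:sub}
\Per(F\cap F')+\Per(F\cup F')\le\Per(F)+\Per(F').
\end{equation}

\begin{definition}
Let $\Omega$ be a compact Riemannian manifold with $R\ge0$ and boundary $\Sigma$. An \emph{admissible extension} is a smooth asymptotically flat manifold $(M,g)$ with $R\ge0$ and $\partial M=\Sigma$, such that $\Omega\cup M$ is a smooth Riemannian manifold in which $\Omega$ is outward-minimizing. The \emph{Bartnik mass} $\mb(\Omega)$ is the infimum of the ADM masses of the admissible extensions.
\end{definition}

The outward-minimizing condition is due to H. Bray \cite{Bray}. See \cite{J2} for other boundary conditions. The proof of Theorem \ref{thm:min} never alters an extension near $\Sigma$, so it applies to those as well.

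For a bounded subset $F$ of an asymptotically flat manifold $N$ with boundary, $\Per(F)$ denotes the perimeter of the union of $F$ with a collar attached along $\partial N$. Thus $\Per(\emptyset)=|\partial N|$. Sets that minimize $\Per$ are called \emph{least enclosures}. They exist when the metric is smooth, and in dimension three their boundaries are smooth minimal surfaces away from $\partial N$.

We recall the density estimates for perimeter minimizers. Suppose that the metric is uniformly equivalent to the Euclidean one on a coordinate ball $B(x,r)$, that $F$ minimizes perimeter there, and that $x\in\partial F$. Then
\begin{equation}\label{eq:density}
|F\cap B(x,r)|\ge cr^n,\qquad \Per(F;B(x,r))\ge cr^{n-1},
\end{equation}
where $c>0$ depends only on $n$ and the equivalence constant. The volume bound uses only the competitors $F\smallsetminus B(x,s)$. It therefore holds at every point of the support of $F$, and also up to a smooth outer obstacle. By the perimeter bound, a minimizing boundary of bounded area avoids the middle of any sufficiently large, nearly Euclidean annulus. This is how ``tentacles'' are excluded in \cite{JL}.

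\begin{definition}
Let $(N,h)$ be a $C^0$ asymptotically flat manifold with outward-minimizing boundary. Consider the open set of points of $\interior N$ having a neighborhood that meets every least enclosure in a null set. By \eqref{eq:density}, it contains the complement of a compact set. Its unbounded component is the \emph{exterior of the minimizing hull} of $\partial N$.
\end{definition}

Finally, we use the Riemannian Penrose inequality \cite{Bray} in the following form. Let $(M^3,g)$ be smooth and asymptotically flat with $R\ge0$. If a closed minimal surface encloses $\partial M$ (it may be $\partial M$ itself), and every surface enclosing $\partial M$ has area at least $A$, then $\madm(M,g)\ge\sqrt{A/16\pi}$.

\section{Outline of proof and discussion of key difficulties}\label{sec:outline}

After a short time $T$, the Ricci--DeTurck flows of $g_1$ and $g_2$ are smoothly close, so a cutoff function glues them. The real problem is to join $g_j(T)$ to $g_j$ itself. It is natural to run the flow for a time $t(x)$ that decreases from $T$ to $0$, in the spirit of D. Yang's local Ricci flow \cite{Yang}. However, the curvature at time $t$ may have size $1/t$ for arbitrarily small $t$. The resulting error in scalar curvature is then of order $|\nabla t|\,t^{-3/2}$ or worse, and no choice of $t(x)$ makes it small.

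Instead we put $t=\lambda r^2$, for a small constant $\lambda$, and form the Lorentzian metric
\[
\bg=-dr^2+g(\lambda r^2).
\]
Related spacetime metrics appear in \cite{Per,CT}. The Gauss equation for a spacelike hypersurface with unit normal $\nu$ reads
\begin{equation}\label{eq:gauss}
R=2G(\nu,\nu)+|\mathrm{II}|^2-H^2,
\end{equation}
where $G$ is the Einstein tensor of $\bg$. The second fundamental form, which we cannot control, has a favorable sign. So we need two things.

The first is an energy condition: $2G(\nu,\nu)$ should be almost at least $\kappa$ when $\nu$ is close to $\partial_r$. This holds because the scalar curvature that the flow has produced dominates $t|\Ric|^2$ pointwise. The second is a hypersurface that joins $\{r=0\}$ to $\{r=\sqrt{T/\lambda}\}$ with small slope and controlled mean curvature. We build it from a solution of the heat equation. The Laplacian of this solution is not small, but it too is dominated by the scalar curvature produced.

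For Theorem \ref{thm:min}, we replace a piece of $g_i$ by its Ricci flow. Minimality forces the scalar curvature produced on that piece to be no larger, in $L^1$, than the cost of gluing it in. This gives an $L^2$ estimate for the Ricci curvature, which in dimension three is strong enough to start a bootstrap.

\section{Estimates along the Ricci flow}\label{sec:flow}

In this section and the next we fix a continuous metric $h$ on a manifold $U$, a smooth function $\kappa$, a smooth domain $K\subset U$, and numbers $\epsilon>0$ and $0<a\le\frac14$. Choose smooth domains
\[
K\Subset D_1\Subset D_2\Subset D_3\Subset D_4\subset U.
\]
Embed a neighborhood of $D_4$ in a closed manifold $X$. Using a fixed cutoff function and a fixed metric on $X$, we extend every metric on $U$ from $D_4$ to $X$, without changing its name. We extend $\kappa$ as well.

Let $\bar g(t)$ be the Ricci flow of a smooth metric close to $h$. The Ricci--DeTurck flow with this background is
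\[
\partial_tg=-2\Ric+\mathcal L_Wg,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}).
\]
We use the following facts from \cite[Section 3]{BG}, which builds on \cite{Sim,KL}. If $\bar g(0)$ is close enough to $h$, there are $\delta,T_0>0$ such that every continuous metric $g$ with $|g-h|<\delta$ has a solution $g(t)$, $0<t\le T_0$. It converges uniformly to $g$ as $t\to0$, it is smooth up to $t=0$ if $g$ is smooth, and
\begin{equation}\label{eq:flow}
|g(t)-h|<\epsilon/2,\qquad|\bar\nabla^jg(t)|\le C_jt^{-j/2},\qquad \sup|g_1(t)-g_2(t)|\le C\sup|g_1-g_2|.
\end{equation}
We take $\epsilon$ small, so that all of these metrics are uniformly equivalent. It follows that $|W|\le Ct^{-1/2}$ and $|\nabla^j\Rm|\le C_jt^{-1-j/2}$. Interpolation at scale $\sqrt t$ gives
\begin{equation}\label{eq:stab}
|\bar\nabla^j(g_1(t)-g_2(t))|\le C_j\,t^{-j/2}\sup|g_1-g_2|^{1-a}.
\end{equation}

If $\Phi_t$ is a family of diffeomorphisms generated by $-W$, then $\Phi_t^*g(t)$ is a Ricci flow. Its heat operator corresponds to
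\[
\Box=\partial_t-\Delta_{g(t)}-W\cdot\nabla=\partial_t-g^{ij}\bar\nabla_i\bar\nabla_j .
\]
In particular, $\Box$ of a fixed smooth function is bounded.

From now on $g$ is smooth, $|g-h|<\delta$, and $R(g)\ge\kappa$ on $D_4$. We allow $\delta$ and $T_0$ to decrease. \emph{All constants are independent of $g$.}

We begin with a local maximum principle of the kind found in \cite{Bam,LT}.

\begin{lemma}\label{lem:max}
Let $D\Subset D'$ be smooth domains and $\Lambda>0$. Let $Q$ be smooth on $D'\times[0,T_0]$, with $\Box Q\ge0$, $Q\ge-\Lambda/t$, and $Q(\cdot,0)\ge0$. Then $Q\ge-t$ on $D$ for $t\le T_1$, where $T_1>0$ is independent of $Q$ and $g$.
\end{lemma}

\begin{proof}
Fix a smooth function $d$ with $d\ge1$ on $D$ and $\{d\ge0\}\Subset D'$. Let
\[
b=t^{-1}\exp\big(t^{-1/12}-d\,t^{-1/3}\big).
\]
On the region $\{d\ge t^{1/4}\}$ we have, for small $t$,
\[
\Box b\ge b\left(\tfrac14t^{-13/12}-t^{-1}-Ct^{-2/3}\right)\ge0.
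\]
On its lateral boundary $b=1/t$, and everywhere $b>0$. The maximum principle gives $Q\ge-\Lambda b$ on the region. On $D$ we have $\Lambda b\le t$ for small $t$.
\end{proof}

The next lemma is in the spirit of B. Wang's estimate of Ricci curvature by scalar curvature \cite{Wang}.

\begin{lemma}\label{lem:P}
There is $C_1$ such that $P:=R-\kappa+C_1t$ satisfies
\begin{align}
t+c\sum_{j=0}^2t^{j+1}|\nabla^j\Ric|^2\le P&\le C/t&&\text{on }D_3,\label{eq:P}\\
|\nabla R|&\le C(P/t)^{3/4}&&\text{on }D_2.\label{eq:gradR}
\end{align}
\end{lemma}

\begin{proof}
Let $N_j=t^{j+1}|\nabla^j\Ric|^2$. The Ricci tensor solves the linear equation $\partial_t\Ric=\Delta\Ric+\Rm*\Ric$. The bounds on $\nabla^j\Rm$ therefore give
\[
t\,\Box N_j\le-2N_{j+1}+C\sum_{l\le j}N_l,\qquad\text{while}\qquad t\,\Box R=2N_0.
\]
For small $\beta>0$ and large $C'$, the function
\[
Q=R-\kappa-\beta N_0-\beta^2N_1-\beta^3N_2+C't
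\]
thus satisfies $\Box Q\ge0$. It is at least $-C/t$, and it is initially nonnegative on $D_4$. Lemma \ref{lem:max} gives the lower bound in \eqref{eq:P}. The upper bound is immediate.

To prove \eqref{eq:gradR}, we use a variant of Glaeser's inequality. Let $\gamma$ be a unit speed geodesic of $g(t)$ starting in $D_2$, and put $F(s)=tP(\gamma(s\sqrt t))$ for $|s|\le2$. Then $0\le F\le C$ and $|F''''|\le C$. By \eqref{eq:P} and the bound $|\nabla^2\kappa|\le Ct^{-1/2}$, we also have $|F''(0)|\le CF(0)^{1/2}$. Take $s=cF(0)^{1/4}\le1$. Since $F(\pm s)\ge0$, Taylor's theorem gives
\[
\big|F'(0)s+\tfrac16F'''(0)s^3\big|\le CF(0).
\]
The same holds with $2s$ in place of $s$. Eliminating $F'''(0)$ gives $|F'(0)|\le CF(0)^{3/4}$, that is, $|\nabla P|\le C(P/t)^{3/4}$. Finally, $|\nabla\kappa|\le C$ and $P\ge t$.
\end{proof}

We now construct the function that will define our hypersurface.

\begin{lemma}\label{lem:u}
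There is a smooth solution of $\Box u=0$ on $X\times[0,T_0]$ such that $u>\frac23$ on $K$, $u<\frac13$ outside $\interior D_1$, and
\begin{align}
|\nabla^ju|&\le Ct^{(1-a-j)/2}\quad(1\le j\le4)&&\text{on }X,\label{eq:du}\\
(\Delta u)^2&\le C\big(t^{-(1+a)/2}P+t^{-2a}\big)&&\text{on }D_1.\label{eq:lapu}
\end{align}
\end{lemma}

\begin{proof}
Let $p=n/a$. Fix a smooth function $\varphi$ equal to $1$ on $K$ and supported in $\interior D_1$. Since $h$ is continuous, Calder\'on--Zygmund theory shows that $1-\Delta_h:W^{1,p}\to W^{-1,p}$ is an isomorphism. By density, there is a smooth $\psi$ such that $(1-\Delta_h)^{-1}\psi$ is uniformly within $\frac18$ of $\varphi$.

In weak form, the operator $1-\Delta_g$ depends continuously, in norm, on $g\in C^0$. So for small $\delta$, the smooth solution of $u_0-\Delta_gu_0=\psi$ satisfies
\[
|u_0-\varphi|\le\tfrac16,\qquad\|u_0\|_{W^{1,p}}\le C,\qquad|\Delta_gu_0|\le C.
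\]
In particular, $u_0$ is bounded in $C^{1-a}$.

Let $u$ solve $\Box u=0$ with initial value $u_0$. Fix an embedding of $X$ in a Euclidean space. For large $C$, the function $(|x-x_0|^2+Ct)^{(1-a)/2}$ is a supersolution. Comparison gives
\[
|u(x,t)-u_0(x_0)|\le C(|x-x_0|^2+t)^{(1-a)/2}.
\]
This proves the first assertions, and interior Schauder estimates at scale $\sqrt t$ give \eqref{eq:du}.

For \eqref{eq:lapu}, let $\chi$ be a cutoff function equal to $1$ on $D_2$ and supported in $\interior D_3$. Let $Z\ge0$ solve $\Box Z=0$ on $D_3$, with zero boundary values and initial value $\chi|\nabla u_0|^2$. We have $\partial_t\,dV=(-R+\Div W)\,dV$, and $R\ge-C$ on $D_3$ by \eqref{eq:P}. The terms involving $W$ combine to a divergence, so for every $q\ge2$,
\[
\frac d{dt}\int_{D_3}Z^q\,dV+2\int_{D_3}|\nabla Z^{q/2}|^2\,dV\le C\int_{D_3}Z^q\,dV.
\]
The metrics $g(t)$ satisfy a uniform Sobolev inequality. Moser iteration therefore gives
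\[
Z\le Ct^{-n/p}\|Z(0)\|_{L^{p/2}}\le Ct^{-a}.
\]

Along the Ricci flow, $\Box\Delta u=2\langle\Ric,\nabla^2u\rangle$ and $\Box|\nabla u|^2=-2|\nabla^2u|^2$. Hence Perelman's weighted scalar curvature \cite{Per} satisfies
\[
\Box\big(R\pm2\Delta u-|\nabla u|^2\big)=2|\Ric\pm\nabla^2u|^2\ge0.
\]
For large $C'$, Lemma \ref{lem:max} applies on $D_1\Subset D_2$ to
\[
R-\kappa\pm2\Delta u-|\nabla u|^2+Z+C'(1+t).
\]
It gives $|\Delta u|\le P+Ct^{-a}$ on $D_1$. Consequently $(\Delta u)^2\le2|\Delta u|P+Ct^{-2a}$, and \eqref{eq:du} completes the proof.
\end{proof}

\section{A localized Ricci flow and the proof of Theorem \ref{thm:glue}}\label{sec:local}

\begin{prop}[Localized Ricci flow]\label{prop:local}
For $0<T<T_0$, there is a smooth metric $\hat g$, equal to $g(T)$ near $K$ and to $g$ outside $D_1$, such that
\[
|\hat g-h|<\epsilon\quad\text{and}\quad R(\hat g)\ge\kappa-CT^{1-2a}\quad\text{on }D_4.
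\]
\end{prop}

\begin{proof}
Let $\tilde g(t)=\Phi_t^*g(t)$ be the Ricci flow with $\Phi_0=\mathrm{id}$. Put $t=\lambda r^2$, and let
\[
\bg=-dr^2+\tilde g(\lambda r^2).
\]
This is a smooth Lorentzian metric, also across $r=0$. Its slices have second fundamental form $k=-2\lambda r\Ric$, so $|k|^2=4\lambda t|\Ric|^2$. By \eqref{eq:P}, we can fix $\lambda\in(0,1)$ so that
\begin{equation}\label{eq:lambda}
|k|^2+8(\tr k)^2\le P/2\quad\text{on }D_3.
\end{equation}
Constants may now depend on $\lambda$. We use two sets of coordinates on the spacetime, $(x,r)$ and $(y,r)$, where $y=\Phi_t(x)$. The sets $K$ and $D_j$ refer to $y$. Derivatives are taken in the coordinates $(x,r)$ unless we say otherwise.

\smallskip\noindent\emph{Step 1: the energy condition.}
The Gauss and Codazzi equations and the contracted Bianchi identity give
\[
2G(\partial_r,\partial_r)=R+(\tr k)^2-|k|^2,\qquad |G(\partial_r,e)|\le\lambda r|\nabla R|
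\]
for a unit vector $e$ tangent to a slice. Every component of $G$ that is not of this mixed type is bounded by $C(|\Ric|+|k|^2+|\partial_rk|)$. Moreover, $|\partial_rk|\le C(|\Ric|+t|\nabla^2\Ric|)$. By \eqref{eq:P}, these components are at most $C(P/t)^{1/2}$ on $D_3$.

Let $\nu$ be a unit timelike vector over $D_2$ whose spatial part has length $\eta\le\frac12$. By \eqref{eq:gradR} and Young's inequality,
\begin{equation}\label{eq:energy}
\begin{split}
2G(\nu,\nu)&\ge R-|k|^2-C\eta\,t^{-1/4}P^{3/4}-C\eta^2t^{-1/2}P^{1/2}\\
&\ge R-|k|^2-P/4-C\eta^4/r^2.
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 2: the hypersurface.}
Choose a smooth $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$, with $|\chi'|+|\chi''|\le C\chi^{1-a}$. A high power of any cutoff function will do. Define $r_0>0$ by $T=\lambda r_0^2$. With $u$ from Lemma \ref{lem:u}, set
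\[
w=r_0\chi(u),\qquad \Gamma=\{r=w\}.
\]
Consider a point of $\Gamma$ with $r>0$. It lies over $D_1$, and there
\[
r_0(|\chi'|+|\chi''|)\le Cr_0^ar^{1-a}.
\]
By \eqref{eq:du} and the heat equation, the first derivatives of $u$ in space and in $r$ are $O(r^{-a})$, and the second derivatives are $O(r^{-1-a})$. Put
\[
B=r_0^ar^{1-2a}\le r_0^{1-a}.
\]
Then the first derivatives of $w$ are $O(B)$, and its second derivatives are $O(B/r)$. Since $r|W|\le C$, the first derivatives are $O(B)$ in the coordinates $(y,r)$ as well. At $r=0$ we have $\partial_rw=0$.

So for small $T_0$, and for each fixed $y$, the function $r-w$ has positive derivative at each of its zeros. It is nonpositive at $r=0$ and nonnegative at $r=r_0$. Hence $\Gamma$ is a smooth graph $r=f(y)$ with $|df|\le Cr_0^{1-a}$. Moreover, $f=r_0$ near $K$ and $f=0$ outside $D_1$.

In the coordinates $(y,r)$,
\[
\bg=-dr^2+g_{ij}(t)\,(dy^i+2\lambda rW^idr)(dy^j+2\lambda rW^jdr).
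\]
Let $\hat g$ be the metric induced on $\Gamma$, parametrized by $y$. Then $\hat g=g(\lambda f^2)+O(|df|)$, and $\hat g=g(\lambda f^2)$ wherever $f$ is locally constant. This gives every assertion except the curvature bound.

\smallskip\noindent\emph{Step 3: the scalar curvature.}
Consider again a point of $\Gamma$ with $r>0$, and let $F=r-w$. In an orthonormal frame with $e_0=\partial_r$, the spacetime Hessian of $F$ has components
\[
F_{ij}=-\nabla^2_{ij}w-(1-\partial_rw)k_{ij}=O(1/r),\qquad F_{0i}=O(B/r),\qquad F_{00}=O(B/r).
\]
The normal $\nu$ of $\Gamma$ has spatial part $O(B)$. So the projection onto $T\Gamma$ has components $\delta^{ij}+O(B^2)$, $O(B)$, and $O(B^2)$, respectively. Since $\bg(\nabla F,\nabla F)=-1+O(B)$, the mean curvature of $\Gamma$ satisfies
\[
|H|\le2|\tr k|+2|\Delta w|+CB^2/r.
\]
By \eqref{eq:du} and \eqref{eq:lapu},
\[
(\Delta w)^2\le Cr_0^{2a}r^{2-2a}\big(r^{-1-a}P+r^{-4a}\big)\le Cr_0^{1-a}P+Cr_0^{2-4a}.
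\]
Also $B^4/r^2=r_0^{4a}r^{2-8a}\le r_0^{2-4a}$. For small $T_0$ we conclude that
\[
H^2\le8(\tr k)^2+P/4+CT^{1-2a}.
\]
Combining this with \eqref{eq:gauss}, \eqref{eq:lambda}, and \eqref{eq:energy} gives
\[
R(\hat g)\ge R-P-CT^{1-2a}=\kappa-C_1t-CT^{1-2a}.
\]
This proves the bound on $\{f>0\}$, and by continuity on its closure. Elsewhere $\hat g=g$ locally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Choose $K$ to contain the closure of $\{0<\zeta<1\}$ in its interior, and choose $a\le\frac12-\theta$. Let $\sigma=\sup_U|g_1-g_2|$, which we may assume is positive. As in \cite{Lee}, take $T=\sigma^{1/2}$. This is less than $T_0$ if $\delta$ is small. Apply Proposition \ref{prop:local} to $g_1$ and $g_2$, and set
\[
g=\zeta\hat g_1+(1-\zeta)\hat g_2.
\]
Outside $K$, this metric is locally $\hat g_1$ or $\hat g_2$, so $R(g)\ge\kappa-C\sigma^{1/2-a}$ there. On $K$ it is $g_2(T)+\zeta(g_1(T)-g_2(T))$. By \eqref{eq:flow} and \eqref{eq:stab}, its scalar curvature differs from that of $g_2(T)$ by at most $C\sigma^{1-a}/T=C\sigma^{1/2-a}$.
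\end{proof}

\begin{remark}\label{rem:seq}
A diagonal argument gives the following sequential form. If $g_1^i$ and $g_2^i$ converge uniformly to $h$ on $U$, and their scalar curvatures are at least $-o(1)$ there, then the glued metrics can be chosen with the same two properties. By shrinking $U$ first, we can confine the modifications to a fixed compact set.
\end{remark}

\section{Conformal deformations and the proof of Theorem \ref{thm:exact}}\label{sec:conf}

Let $a_n=4(n-1)/(n-2)$. In this section $D$ is a connected smooth domain. The first lemma is a version of Lohkamp's truncation of conformal factors \cite{Loh}.

\begin{lemma}\label{lem:trunc}
Let $k$ be a smooth metric on $D$ and $q\in C_c^\infty(\interior D)$. Suppose that $-a_n\Delta u+qu=0$, that $u=1$ on $\partial D$, and that $0<u<1$ on $\spt q$. Then there is a smooth $\tilde u$, equal to $1$ near $\partial D$, such that $u\le\tilde u\le1$ and
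\[
R\big(\tilde u^{4/(n-2)}k\big)\ge\tilde u^{-4/(n-2)}\big(R(k)-q\big).
\]
\end{lemma}

\begin{proof}
By the maximum principle, $0<u\le1$. Choose $b<1$ with $u\le b$ on $\spt q$. Let $\Psi:[0,1]\to[0,1]$ be smooth and concave, equal to $1$ near $1$, and of the form $\Psi(s)=(1+c)s$ on $[0,b]$. Then $\tilde u=\Psi(u)$ satisfies
\[
-a_n\Delta\tilde u\ge-\Psi'(u)\,qu=-q\tilde u.
\]
The claim follows from the formula for scalar curvature under conformal change.
\end{proof}

The next lemma says that a gain of scalar curvature in one place can pay for a smaller loss in another.

\begin{lemma}\label{lem:spread}
Fix a compact set $K\subset\interior D$, an exponent $p>n/2$, and a class of uniformly equivalent metrics on $D$. There is $C$ with the following property. Suppose that $k$ is a smooth metric in the class and $R(k)\ge f-e1_K$. Here $e>0$ is a constant, and $f\ge0$ is smooth and supported in $K$, with
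\[
\int f\ge Ce,\qquad\|f\|_{L^p}\le1/C.
\]
Then there is a smooth metric $k'$, equal to $k$ near $\partial D$, with $R(k')\ge0$ and $|k'-k|\le C\|f\|_{L^p}$.
\end{lemma}

\begin{proof}
Fix a cutoff function $\chi$ equal to $1$ on $K$ and supported in $\interior D$. Solve
\[
-a_n\Delta w=f/2-e\chi,\qquad w|_{\partial D}=0.
\]
The Green's functions of uniformly equivalent metrics are uniformly comparable on compact subsets of the interior \cite{LSW}. Hence $w\ge c\int f-C'e>0$ on $\spt\chi$. The De Giorgi--Moser estimate gives $|w|\le C'(\|f\|_{L^p}+e)\le\frac12$. Now apply Lemma \ref{lem:trunc} to
\[
u=1-w,\qquad q=(f/2-e\chi)/u\le f-e\chi\le R(k).\qedhere
\]
\end{proof}

We also need a one-sided form of Corvino's deformation theorem \cite{Cor} at low regularity. For $p>n$, scalar curvature is a smooth map from $W^{1,p}$ metrics on $D$ to $W^{-1,p}(D)$. Indeed, it is a divergence of first derivatives plus a term quadratic in first derivatives, and $L^{p/2}\subset W^{-1,p}$. Multiplication by a $W^{1,p}$ function is bounded on $W^{-1,p}$.

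\begin{lemma}\label{lem:dich}
Let $D_0\Subset D$ be a connected smooth domain and $p>n$. Suppose that smooth metrics $k_j$ converge in $W^{1,p}(D)$ to a metric $k$ with $R(k)=0$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a positive $V\in W^{1,p}_{\mathrm{loc}}(\interior D_0)$ such that $\Delta V=0$ and $\nabla^2V=V\Ric$ weakly, with respect to $k$.
\item[(b)] There are a nonzero $\chi\ge0$ in $C_c^\infty(\interior D)$ and a constant $C$ with the following property. For each small $s>0$ and all sufficiently large $j$, there is a smooth metric $k_j'$, equal to $k_j$ near $\partial D$, with
\[
|k_j'-k_j|\le Cs,\qquad R(k_j')\ge s\chi+2\min\{R(k_j),0\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the linearization of scalar curvature at $k$, and let $\mathcal G:W^{-1,p}\to W^{1,p}_0\subset C^0(D)$ be the inverse of $-a_n\Delta_k$. Consider the subspace of $C^0(D_0)$ formed by the restrictions of the functions $\mathcal G(L\psi)$, where $\psi$ is a smooth symmetric tensor supported in $\interior D_0$.

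Suppose first that this subspace contains no positive function. By the Hahn--Banach theorem, it is annihilated by a probability measure $\mu$ on $D_0$. Since $\mu\in W^{-1,p'}$, its Green's potential $V$ belongs to $W_0^{1,p'}$. It is nonnegative and nonzero, and $\langle L\psi,V\rangle=0$ for all $\psi$ as above. By density, we may take $\psi=\varphi k$ with $\varphi\in C_c^\infty(\interior D_0)$. Then $L\psi=-(n-1)\Delta\varphi$, so $V$ is weakly harmonic in $\interior D_0$. As $k$ is continuous, $V\in W^{1,p}_{\mathrm{loc}}$ there, and $V>0$ by the Harnack inequality. The equation $L^*V=0$ now gives (a).

Otherwise, $\mathcal G(L\psi)>0$ on $D_0$ for some $\psi$. By the maximum principle, the same holds on $\interior D$. Let $\chi$ be a positive multiple of a cutoff function equal to $1$ on $D_0$. Take the multiple so small that $w_0=\mathcal G(L\psi-\chi)$ is positive on $\spt\chi$. Put
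\[
q=R(k_j+s\psi)-R(k_j)-s\chi.
\]
If we let $j\to\infty$ and then $s\to0$, then $q/s\to L\psi-\chi$ in $W^{-1,p}$. So the problem
\[
-a_n\Delta_{k_j+s\psi}\,w+qw=q,\qquad w|_{\partial D}=0,
\]
is solvable, and $w/s\to w_0$ uniformly. In particular, $w>0$ on $\spt q$ and $|w|\le Cs$. Lemma \ref{lem:trunc}, applied to the metric $k_j+s\psi$ and to $u=1-w$, gives (b).
\end{proof}

We record one more observation. If every member of an exhaustion of a connected manifold is static vacuum, then so is the manifold. To see this, normalize the potentials at a point and use the Harnack inequality to pass to a limit.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We claim that there is a smooth metric $h'$ on $U$, equal to $h$ outside a smooth domain $D\subset U$, such that $|h'-h|<\epsilon/2$, $R(h')\ge0$, and $R(h')\not\equiv0$ on $\interior D$. If $R(h)\not\equiv0$, take $h'=h$. Otherwise, choose a connected smooth domain $D_0\subset U$ whose interior is not static vacuum. Then alternative (b) of Lemma \ref{lem:dich} holds with $k_j=h$, and it provides $h'$.

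It suffices to prove the theorem for all large $i$, given sequences $g_1^i,g_2^i$ that converge uniformly to $h$ and have $R\ge0$ on $U$. Glue them by Remark \ref{rem:seq}. Apply the remark again to glue $h$ into the result on a neighborhood of $D$, and then replace $h$ by $h'$ on $D$. We obtain metrics $k^i$ with
\[
|k^i-h|<\epsilon/2+o(1),\qquad R(k^i)\ge f-e_i1_K\quad\text{on }U.
\]
Here $e_i\to0$, while the compact set $K\subset U$ and the nonzero function $f\ge0$ are fixed. Apply Lemma \ref{lem:spread} on a connected smooth domain in $U$ whose interior contains $K$, with $f$ replaced by $\sqrt{e_i}\,f$. This restores $R\ge0$ and changes the metric by $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:semi}}

Choose a connected open set $U\Subset\interior\Omega_1\smallsetminus\Omega_0$ that is not static vacuum and contains the transition region of a cutoff function equal to $1$ near $\Omega_0$ and supported in $\interior\Omega_1$. Let $\epsilon>0$. For small $\delta$, Theorem \ref{thm:exact} gives a metric $\hat g$ on $X$ with $R(\hat g)\ge0$ and $|\hat g-h|<\epsilon$. It equals $g$ on a fixed neighborhood $O$ of $\Omega_0$, and it equals $g'$ outside a compact subset of $\interior\Omega_1$.

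We claim that $\Omega$ is outward-minimizing in $(X,\hat g)$ if $\epsilon$ is small. Let $F_0$ minimize $\hat g$-perimeter among the sets between $\Omega_0$ and $X$. Compactness for sets of finite perimeter, together with the strictness assumption on $\Omega_0$, shows that $|F_0\smallsetminus\Omega_0|\to0$ as $\epsilon\to0$. By the volume bound in \eqref{eq:density}, $F_0\Subset O$ for small $\epsilon$. If $\Omega\subset F\subset X$, then \eqref{eq:sub} gives
\[
\Per_{\hat g}(F)\ge\Per_{\hat g}(F\cap F_0)=\Per_g(F\cap F_0)\ge\Per_g(\Omega).
\]
This proves the claim.

Now let $M'$ be any admissible extension of $(\Omega',g')$. Give $\Omega'\cup M'$ the metric that is $\hat g$ on $\Omega'$ and is unchanged on $M'$. It is smooth, has $R\ge0$, and has the same mass as $M'$. The region $\Omega'$ is still outward-minimizing. So for every bounded $F\supset\Omega$, inequality \eqref{eq:sub} and the claim give
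\[
\Per(F)\ge\Per(F\cap\Omega')\ge\Per(\Omega).
\]
In particular, the complement of $\interior\Omega$ has no compact component. It is therefore an admissible extension of $(\Omega,g)$. Taking the infimum over $M'$ proves the theorem. \qed

\section{Proof of Theorem \ref{thm:min}}

Write $\mb=\mb(\Omega)$ and $m_i=\madm(M_i,g_i)$, and fix $m_*$ with $\mb<m_*<\sqrt{|\Sigma|/16\pi}$. By uniform convergence, $\partial N$ has area $|\Sigma|$ and is outward-minimizing. So $E$ is defined, and the last sentence of the theorem follows from its definition.

\subsection{Admissible perturbations}
Let $Y\subset E$ be closed in $N$ and connected, with smooth compact boundary, and suppose that $Y$ contains the end. Let $Y_i$ be the complement in $M_i$ of the bounded set $N\smallsetminus Y$.

\begin{lemma}\label{lem:adm}
There is $\epsilon_0>0$ such that the following holds for all large $i$. Let $g'$ be a smooth asymptotically flat metric on $M_i$ with $R\ge0$ and mass at most $m_*$. If $g'=g_i$ outside $Y_i$ and $|g'-g_i|\le\epsilon_0$ everywhere, then $(M_i,g')$ is admissible.
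\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are such metrics $g_i'$ with $\sup|g_i'-g_i|\to0$ whose least enclosures $F_i$ have perimeter less than $|\Sigma|$. By \eqref{eq:density}, $\partial F_i$ avoids $S_\rho$ for some fixed large $\rho$ and all large $i$.

If $S_\rho\subset F_i$, then the part of $\partial F_i$ beyond $S_\rho$ is a closed minimal surface enclosing $\Sigma$. Every surface enclosing $\Sigma$ has $g_i'$-area at least $|\Sigma|-o(1)$. The Penrose inequality then contradicts the bound $m_*$ on the mass. So $F_i$ is disjoint from $S_\rho$, and by minimality $F_i\subset B_\rho$.

A subsequence of the $F_i$ therefore converges in $L^1$ to a least enclosure $F$ in $(N,h)$. Each $\partial F_i$ meets $Y$, since otherwise its $g_i$-area would be less than $|\Sigma|$. By \eqref{eq:density}, some point of $Y$ lies in the support of $F$. This contradicts $Y\subset E$.
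\end{proof}

\subsection{The limit admits no gain of scalar curvature}
Let $K\subset E$ be a smooth domain. Choose $Y$ as above and an open set $U$ with $K\Subset U\Subset Y$. Apply Sections \ref{sec:flow} and \ref{sec:local} with $\kappa=0$, $a=\frac1{20}$, and $\epsilon$ much smaller than $\epsilon_0$. Let $h(t)$ be the Ricci--DeTurck flow of $h$. By \eqref{eq:stab}, $g_i(t)\to h(t)$ smoothly for each $t>0$. So $h(t)$ satisfies \eqref{eq:P}.

\begin{prop}\label{prop:nogain}
There are $C_2,\epsilon_1>0$ such that the following holds for all small $T$. Let $k$ be a smooth metric on $K$, equal to $h(T)$ near $\partial K$, with $|k-h(T)|\le\epsilon_1$. Suppose that
\[
R(k)\ge f-T^{9/10},
\]
where $0\le f\in C_c^\infty(\interior K)$ and $\|f\|_{L^{7/4}}\le\epsilon_1$. Then $\int f\le C_2T^{9/10}$.
\end{prop}

\begin{proof}
Let $\hat g_i$ be the metric on $M_i$ obtained from $g_i$ by Proposition \ref{prop:local}. Put $k_i=\hat g_i+(k-h(T))$, where the tensor in parentheses is extended by zero. Then $k_i\to k$ smoothly on $K$. So for large $i$,
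\[
R(k_i)\ge f-e\chi,\qquad e=CT^{9/10},
\]
where $\chi$ is a fixed cutoff function equal to $1$ on $D_1$ and supported in $U$. Also $|k_i-g_i|\le\epsilon_0/2$ if $\epsilon_1$ is small.

We repeat the proof of Lemma \ref{lem:spread}, with a free boundary condition at infinity. Consider the Hilbert space of functions on $(Y_i,k_i)$ that have finite Dirichlet energy and vanish on $\partial Y$. In this space, let $w$ be the weak solution of
\[
-8\Delta w=f/2-e\chi.
\]
Fix $\rho$ such that the interior of $B_\rho$ contains $\partial Y$ and $\spt\chi$. Testing with truncations shows that, beyond $S_\rho$, the function $w$ lies between its extreme values on $S_\rho$. The energy estimate and the De Giorgi--Moser estimate on $Y\cap B_{2\rho}$ then give
\[
|w|\le C\big(\|f\|_{L^{7/4}}+e\big).
\]
The solution with source $f/2$ alone is nonnegative, so it dominates the Dirichlet solution on $Y\cap B_{2\rho}$. Thus
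\[
w\ge c\int f-Ce\qquad\text{on }\spt\chi,\text{ on }S_\rho,\text{ and beyond }S_\rho.
\]
These constants do not depend on $i$, although we know nothing about $M_i$ outside $B_{2\rho}$. Finally, testing with a function equal to $1$ near infinity shows that $w$ has zero flux there.

Suppose that $\int f>C_2T^{9/10}$ with $C_2$ large. Then the lower bound for $w$ exceeds a number $\beta>0$ independent of $i$. Let $u=1-w$ and $q=(f/2-e\chi)/u$. Form $\tilde u=\Psi(u)$ as in Lemma \ref{lem:trunc}, taking $\Psi(s)=(1+\beta/2)s$ on $[0,1-\beta]$. Extend $\tilde u$ by $1$ to $M_i$.

The metric $\tilde u^4k_i$ has $R\ge0$ and equals $g_i$ outside $Y_i$. It is within $\epsilon_0$ of $g_i$ if $\epsilon_1$ and $T$ are small. Near infinity, $\tilde u$ is harmonic with zero flux, and its limit is at most $1-\beta/2$. So the metric is asymptotically flat, with mass at most $(1-\beta/2)^2m_i$. Since $\mb>0$, this is less than $\mb$ for large $i$. By Lemma \ref{lem:adm} the metric is admissible, which is a contradiction.
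\end{proof}

\subsection{Regularity}
Fix connected smooth domains $D_0\Subset D\Subset K_1\Subset K$. Since $K$ was arbitrary, $D_0$ can be any connected smooth domain in $E$.

Let $P=R(h(t))+C_1t$, and let $\varphi$ be a cutoff function equal to $1$ on $K_1$ and supported in $\interior K$. We claim that for small $t$,
\begin{equation}\label{eq:L1}
\int\varphi P\le2C_2t^{9/10}.
\end{equation}
If not, choose $s\in(0,1)$ so that $f=s\varphi P$ has integral $2C_2t^{9/10}$. Since $f\le C/t$, we have $\int f^{7/4}\le Ct^{9/10-3/4}$, which tends to zero. This contradicts Proposition \ref{prop:nogain} with $k=h(t)$.

By \eqref{eq:P} and \eqref{eq:L1},
\[
\int_{K_1}|\Ric|^2\le Ct^{-1/10},\qquad\int_{K_1}|\nabla\Ric|^2\le Ct^{-11/10}.
\]
Interpolate these with $|\Ric|\le Ct^{-1}$ and $|\nabla\Ric|\le Ct^{-3/2}$, and apply the Sobolev inequality to the function $|\Ric|$. We obtain
\begin{equation}\label{eq:int}
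\sup_{K_1}|\Ric|+\|\nabla\Ric\|_{L^{7/2}(K_1)}\le Ct^{-67/70}.
\end{equation}
The right side is integrable at $t=0$.

Let $\tilde h(t)=\Phi_t^*h(t)$ be the Ricci flow with $\Phi_{t_0}=\mathrm{id}$, where $t_0$ is small. Since $|W|\le Ct^{-1/2}$, the maps $\Phi_t$, $t\le t_0$, move points by at most $C\sqrt{t_0}$, and they converge uniformly to a map $\Phi_0$ as $t\to0$. In particular, $\Phi_t(D)\subset K_1$. By \eqref{eq:int}, the metrics $\tilde h(t)$ converge uniformly on $D$, and their Christoffel symbols converge in $L^{7/2}$. Thus $\tilde h(t)$ converges in $W^{1,7/2}(D)$ to a metric $k$. By \eqref{eq:L1}, $R(k)=0$.

Apply Lemma \ref{lem:dich} to $k_j=\tilde h(t_j)$, where $t_j\to0$. Suppose that (b) holds, and fix a small $s$. Push $k_j'$ and $s\chi$ forward by $\Phi_{t_j}$, and extend the metric by $h(t_j)$. Since $R(h(t_j))\ge-C_1t_j$, Proposition \ref{prop:nogain} applies and gives $cs\le C_2t_j^{9/10}$. This fails for large $j$. So (a) holds.

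The metric $\gamma=V^2k$ and the function $v=\log V$ then belong to $W^{1,7/2}_{\mathrm{loc}}(\interior D_0)$ and satisfy
\[
\Ric(\gamma)=2\,dv\otimes dv,\qquad\Delta_\gamma v=0
\]
weakly. Harmonic coordinates for $\gamma$ are of class $W^{2,7/2}\subset C^1$; see \cite[Chapter 3]{Tay}. In these coordinates the system is elliptic, with right side quadratic in first derivatives. Since $\frac72>3$, the usual bootstrap shows that $\gamma$ and $v$ are smooth. So, after a $C^1$ change of coordinates, $(\interior D_0,k)$ is smooth and static vacuum.

Both $\tilde h(t)\to k$ and $h(t)\to h$ uniformly. Hence $\Phi_0$ is injective on $\interior D_0$ and locally preserves distances from $k$ to $h$. For small $t_0$, the image of $\interior D_0$ contains any given compact subset of $\interior D_0$. Isometries between smooth Riemannian manifolds are smooth, by the Myers--Steenrod theorem. So these maps define a new smooth structure on $E$, in which the length metric of $h$ comes from a smooth metric $h_*$. By the observation after Lemma \ref{lem:dich}, $(E,h_*)$ is static vacuum, with a potential $V>0$.

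We need to know that the convergence of the $g_i$ is compatible with the new structure. On a compact subset of $E$, the map $\Phi_0^{-1}$ is a $C^1$ embedding from the new structure into $D_0$. Approximate it in $C^1$ by smooth embeddings, and compose with $\Phi_t$ for small $t$. The resulting smooth embeddings tend uniformly to the identity, and they pull $h$ back to metrics that tend uniformly to $h_*$. After modifying the Cheeger--Gromov embeddings by these maps, we may therefore regard the $g_i$ as smooth metrics in the new structure, converging to $h_*$ uniformly on any given compact subset of $E$.

\subsection{Asymptotics and mass}
In the original coordinates at infinity, $V$ is a positive weak solution of a uniformly elliptic equation in divergence form. So it has a finite limit, and if the limit is zero, then $V\le C/|x|$ \cite{SW}.

We rule out a zero limit. M. Anderson's estimate \cite{And} says that on a static vacuum 3-manifold, $|\Ric|+|\nabla\log V|^2$ is at most a constant times the inverse square of the distance to the boundary. Together with elliptic regularity, it shows that the rescaled metrics $\rho^{-2}h_*$ subconverge smoothly on annuli as $\rho\to\infty$. By $C^0$ asymptotic flatness, the limit is Euclidean $\R^3\smallsetminus\{0\}$. The potentials, normalized at a point of $S_\rho$, subconverge to a positive function with zero Hessian, which must be constant. Hence the ratio of any two values of $V$ on $\{\rho\le|x|\le2\rho\}$ tends to $1$. This is incompatible with $V\le C/|x|$. We may thus normalize $V$ to tend to $1$.

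By Moise's theorem, the end of $E$ is diffeomorphic to the complement of a ball in the new smooth structure as well. M. Reiris \cite{Rei} proved that a complete stationary vacuum end of this topology, with lapse bounded away from zero, is asymptotically flat. The standard expansion of static metrics \cite{Beig} then gives coordinates in which
\[
h_*=\Big(1+\frac m{2|x|}\Big)^4\delta+O_2(|x|^{-2}),
\]
where $m$ is the ADM mass. It remains to prove that $m=\mb$.

Fix smooth radial superharmonic functions $\omega_\pm$ on $\R^3\smallsetminus\{0\}$ such that
\begin{align*}
\omega_+&=0\ \text{ for }|y|\le3,&\omega_+&=\tfrac1{2|y|}-\mathrm{const}\ \text{ for }|y|\ge4,\\
\omega_-&=0\ \text{ for }|y|\ge\tfrac13,&\omega_-&=\mathrm{const}-\tfrac1{2|y|}\ \text{ for }|y|\le\tfrac14.
\end{align*}
For $\eta>0$ and large $\rho$, put $y=x/\rho$ and
\[
s_\pm=\Big(1+\frac m{2|x|}+\frac\eta\rho\,\omega_\pm(y)\Big)^4\delta.
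\]
The metric $s_+$ is Schwarzschild for $|y|\ge4$, with mass $m+\eta+O(1/\rho)$. The metric $s_-$ is Schwarzschild for $|y|\le\frac14$, with mass $m-\eta+O(1/\rho)$. We use $s_-$ only when $0<\eta<m$, and we cut it off at its horizon.

We build two manifolds. The first consists of the inner part of $(M_i,g_i)$, followed by $h_*$ near $|y|=1$, followed by $s_+$. The second consists of $s_-$, followed by $h_*$ near $|y|=1$, followed by the outer part of $(M_i,g_i)$. All transitions take place in $\frac12<|y|<2$. Between $g_i$ and $h_*$ we use Remark \ref{rem:seq}, and between $h_*$ and $s_\pm$ we use a cutoff function.

Scale the metrics by $\rho^{-2}$. If $i$ is large, depending on $\rho$, then the transitions lose $O(\rho^{-2})$ in scalar curvature, while $\omega_\pm$ provides a gain of order $\eta/\rho$ on a fixed ball. For large $\rho$, Lemma \ref{lem:spread} therefore restores $R\ge0$ by a small change on
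\[
A=\{\tfrac15\le|y|\le5\}.
\]
Call the resulting unscaled metrics $g^+$ and $g^-$. Both are uniformly close to the Euclidean metric on $\{\frac1{10}\le|y|\le10\}$. Their least enclosures have perimeter bounded independently of $\rho$. By \eqref{eq:density}, the boundaries of these enclosures avoid $A$ when $\rho$ is large.

For $g^+$, they also avoid everything beyond $A$. So they lie where $g^+=g_i$, and have area at least $|\Sigma|$. Hence $g^+$ is admissible, and $\mb\le m+\eta+O(1/\rho)$. Letting $\rho\to\infty$ and then $\eta\to0$ gives $m\ge\mb>0$.

For $g^-$, a least enclosure either omits $A$ or contains it. In the first case, part of its boundary encloses the horizon within the Schwarzschild region, so its area is at least that of the horizon. In the second case, part of its boundary encloses $\Sigma$ in $(M_i,g_i)$, so its area is at least $|\Sigma|$. The mass of $g^-$ is $m_i$, and the Penrose inequality gives
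\[
m_i\ge\min\Big\{m-\eta-O(1/\rho),\ \sqrt{|\Sigma|/16\pi}\Big\}.
\]
Let $i\to\infty$, then $\rho\to\infty$, then $\eta\to0$. By \eqref{eq:threshold} we obtain $\mb\ge m$. This completes the proof of Theorem \ref{thm:min}. \qed

\begin{thebibliography}{99}

\bibitem{AH} Z. An and L.-H. Huang, \emph{Strict stability of the ADM mass and static vacuum extensions}, arXiv:2609.28101.

\bibitem{And} M. Anderson, \emph{Scalar curvature, metric degenerations and the static vacuum Einstein equations on 3-manifolds, I}, Geom. Funct. Anal. 9 (1999).

\bibitem{AJ} M. Anderson and J. Jauregui, \emph{Embeddings, immersions and the Bartnik quasi-local mass conjectures}, Ann. Henri Poincar\'e 20 (2019).

\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli, and M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, preprint (2024).

\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

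\bibitem{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{Bar} R. Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. 62 (1989).

\bibitem{Beig} R. Beig, \emph{The static gravitational field near spatial infinity I}, Gen. Relativity Gravitation 12 (1980).

\bibitem{Bray} H. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001).

\bibitem{BMN} S. Brendle, F. Marques, and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

\bibitem{BG2} P. Burkhardt-Guim, \emph{A continuous positive mass theorem for perturbations of Euclidean space}, arXiv:2609.25550.

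\bibitem{CT} E. Cabezas-Rivas and P. Topping, \emph{The canonical expanding soliton and Harnack inequalities for Ricci flow}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{Cor} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. 214 (2000).

\bibitem{Del} E. Delay, \emph{Localized gluing of Riemannian metrics in interpolating their scalar curvature}, Differential Geom. Appl. 29 (2011).

\bibitem{FGP} M. Fogagnolo, G. Gatti, and A. Pluda, \emph{Scalar curvature, inverse mean curvature flow for continuous metrics and applications}, arXiv:2612.04138.

\bibitem{Gro} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{J1} J. Jauregui, \emph{On the lower semicontinuity of the ADM mass}, Comm. Anal. Geom. 26 (2018).

\bibitem{J2} J. Jauregui, \emph{Smoothing the Bartnik boundary conditions and other results on Bartnik's quasi-local mass}, J. Geom. Phys. 136 (2019).

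\bibitem{JL} J. Jauregui and D. Lee, \emph{Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass}, J. Reine Angew. Math. 756 (2019).

\bibitem{JL2} J. Jauregui and D. Lee, \emph{Lower semicontinuity of ADM mass under intrinsic flat convergence}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{Lee} M.-C. Lee, \emph{Quantification of scalar curvature under $C^0$ convergence using smoothing}, arXiv:2604.17759.

\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Some local maximum principles along Ricci flows}, Canad. J. Math. 74 (2022).

\bibitem{LSW} W. Littman, G. Stampacchia, and H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{Loh} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999).

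\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity 32 (2015).

\bibitem{MOT} Y. Mao, S.-J. Oh, and Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.

\bibitem{MY1} L. Mazurowski and X. Yao, \emph{Quantification of $C^0$ convergence in dimension three}, arXiv:2604.14087.

\bibitem{MY2} L. Mazurowski and X. Yao, \emph{A positive mass theorem for continuous metrics}, arXiv:2606.19123.

\bibitem{McC} S. McCormick, \emph{Gluing Bartnik extensions, continuity of the Bartnik mass, and the equivalence of definitions}, Pacific J. Math. 304 (2020).

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Rei} M. Reiris, \emph{Stationary solutions and asymptotic flatness I, II}, Classical Quantum Gravity 31 (2014).

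\bibitem{SW} J. Serrin and H. Weinberger, \emph{Isolated singularities of solutions of linear elliptic equations}, Amer. J. Math. 88 (1966).

\bibitem{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem{Sor} C. Sormani, \emph{Scalar curvature and intrinsic flat convergence}, arXiv:1606.08949.

\bibitem{Tay} M. Taylor, \emph{Tools for PDE}, Math. Surveys Monogr. 81, Amer. Math. Soc., 2000.

\bibitem{TW} A. Touati and J. Wan, \emph{Local flexibility of scalar curvature and applications}, arXiv:2612.39359.

\bibitem{Wang} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012).

\bibitem{Yang} D. Yang, \emph{Convergence of Riemannian manifolds with integral bounds on curvature I}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\end{thebibliography}

\end{document}
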